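\documentclass{article}
\usepackage[english]{babel}
\usepackage[scale=0.75]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\abs}[1]{\left|#1\right|}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{The law of the magnetization in the critical planar Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the probability that the magnetization of the critical Ising model on the square lattice takes one prescribed value. By cutting and colouring pieces of the random-cluster configuration on every scale, we prove a local limit theorem with an everywhere positive density. On the torus, this density is equivalent to $p\,x^7e^{-ax^{16}}$ as $x\to\infty$, which proves the planar case of a 1995 conjecture of Bruce, and we compute $p^2/a$ exactly. We also find the sharp equivalent for $+$ boundary conditions, which has a different form.
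\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Definition of the model and main result}

This article describes the law of the magnetization of the two-dimensional Ising model at its critical point $\beta_c=\frac12\ln(1+\sqrt2)$. On the torus $\T_n=(\Z/n\Z)^2$, with $n\geq3$, we put
$$M=\sum_{x\in\T_n}\sigma_x\,,\qquad
Z_n(z)=\sum_{\sigma\in\{-1,1\}^{\T_n}}\exp\Big(\beta_c\sum_{\{x,y\}\text{ edge}}\sigma_x\sigma_y+zM\Big)\,,\qquad
\psi(h)=\lim_{n\to\infty}\frac{\ln Z_n(h)}{n^2}\,.$$
For real $h$, the corresponding probability measure is denoted by $\PP_{n,h}$, and $\PP_n=\PP_{n,0}$. It is known~\cite{CJNb} that $\psi'(h)\sim Bh^{1/15}$ as $h\downarrow0$, for a constant $B\in(0,\infty)$. We define
$$A=\frac{15B}{16}\,,\qquad a=\frac1{16B^{15}}\,,\qquad \cZ=2^{1/4}+2^{-1/2}\,.$$
Let $g$ be the density of the stable law of index $16/15$ characterized by $\int e^{zx}g(x)\,dx=\exp(Az^{16/15})$ for $\re z\geq0$. Our main result is the following.

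\begin{theorem}\label{thm_main}
There is an even probability density $f$, positive on $\R$ and extending to an entire function, such that
\begin{equation}\label{eq_llt}
\lim_{n\to\infty}\ \sup_{b\,\equiv\,n^2\ \mathrm{mod}\ 2}\ \abs{\frac{n^{15/8}}2\,\PP_n(M=b)-f\Big(\frac b{n^{15/8}}\Big)}\ =\ 0\,.
\end{equation}
Moreover, there exists $c>0$ such that, as $x\to+\infty$,
\begin{equation}\label{eq_tail}
f(x)\ =\ \frac{g(x)}{\cZ}\Big(1+O\big(e^{-cx^8}\big)\Big)\ \sim\ p\,x^7e^{-ax^{16}}\,,\qquad\text{where}\qquad p=\frac1{\cZ}\sqrt{\frac{120\,a}{\pi}}\,.
\end{equation}
\end{theorem}

The ratio $p^2/a=120/(\pi\cZ^2)$ does not change when the magnetization is multiplied by a constant. Our second result covers the values of $b$ much larger than $n^{15/8}$. It uses the rate function $I(s)=\sup_h\big(hs-\psi(h)+\psi(0)\big)$, which satisfies $I(s)\sim as^{16}$ and $I''(s)\sim240\,as^{14}$ as $s\downarrow0$.

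\begin{theorem}\label{thm_lattice}
Let $\varepsilon>0$. Uniformly in $n$ and in $b\equiv n^2\ \mathrm{mod}\ 2$ such that $n^{15/8}\leq b\leq(1-\varepsilon)n^2$, we have
$$\PP_n(M=b)\ =\ \frac2{\cZ_n}\sqrt{\frac{I''(b/n^2)}{2\pi n^2}}\ e^{-n^2I(b/n^2)}\bigg(1+O\Big(\frac{n^{30}}{b^{16}}\Big)\bigg)\,,$$
where $\cZ_n=Z_n(0)e^{-n^2\psi(0)}$ tends to $\cZ$.
\end{theorem}

\subsection{The distribution of the order parameter}

Since the work of Binder~\cite{Binder}, the law of the rescaled magnetization has served to locate critical points and to recognize universality classes. No formula is known for it, even in the plane. Bruce~\cite{Bruce} conjectured that, with periodic boundary conditions, its density behaves like
$$p\,x^{(\delta-1)/2}\exp\big(-ax^{\delta+1}\big)\,,$$
where $\delta$ is the exponent of the critical isotherm, and that $p^2/a$ is determined by the finite-size term of the free energy. Here $\delta=15$, and~\eqref{eq_tail} proves both statements. Hilfer and Wilding~\cite{HW} proposed to describe the same density by means of a stable law of index $1+1/\delta$. Theorem~\ref{thm_main} shows that such a law is exact in the tail, up to the factor $\cZ$ and an exponentially small relative error. This tail is difficult to observe numerically~\cite{HBMJ}, and we refer to~\cite{BDR} for a recent non-rigorous treatment.

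The closest rigorous work is that of Camia, Garban and Newman~\cite{CGN1,CGN2}. In planar domains, they prove that $M/n^{15/8}$ converges in law to a variable $X$, that $\ln\PP(X>x)\sim-\mathrm{const}\cdot x^{16}$, and that the characteristic function of $X$ decays like $\exp(-c|t|^{16/15})$ or faster, so that $X$ has an entire density. Camia, Jiang and Newman~\cite{CJNa,CJNb} then identified the correlation length and the magnetization in a small field. The limiting field has since been related to the spin interfaces~\cite{CGS} and to the Gaussian free field~\cite{AHL}, and the critical magnetization has been studied on random graphs~\cite{PS}. To our knowledge, the planar tail was known only on the logarithmic scale, where neither $x^7$ nor $p$ is visible. The classical local limit theorem of Dobrushin and Tirozzi~\cite{DT} does not apply, since it requires Gaussian fluctuations with a variance proportional to the volume.

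\subsection{Outline of the paper}

For every real $h$ and every $b\equiv n^2$ mod $2$, Fourier inversion gives
\begin{equation}\label{eq_inversion}
\PP_n(M=b)\ =\ \frac1{\pi Z_n(0)}\int_{-\pi/2}^{\pi/2}Z_n(h+it)\,e^{-(h+it)b}\,dt\,.
\end{equation}
We choose $h$ such that $\psi'(h)=b/n^2$, and we split the integral into two parts.

When $|t|$ is at least of order $h$, we show that the integrand is negligible. This is the cutting and colouring step of section~\ref{sec_cut}. Its case $h=0$ yields the local limit theorem, in section~\ref{sec_llt}.

When $|t|$ is small compared with $h$, we replace $Z_n$ with $e^{n^2\psi}$. An error of order one in the exponent would already change $p$, so we need the error to vanish as soon as $nh^{8/15}$ is large. Section~\ref{sec_fs} shows that it is exponentially small in $nh^{8/15}$, as predicted for massive field theories by L\"uscher~\cite{Luscher}. The denominator in~\eqref{eq_inversion} behaves differently: the ratio $Z_n(0)/e^{n^2\psi(0)}$ tends to $\cZ$, and this is where the constant of theorem~\ref{thm_main} comes from.

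Section~\ref{sec_defs} collects the notations and the results that we quote. Section~\ref{sec_plus} treats $+$ boundary conditions, and section~\ref{sec_conclusion} evaluates the integrals.

\subsection{Extension to block spins}

The proof of~\eqref{eq_llt} works for several blocks at once. When $k$ divides $n$, we partition $\T_n$ into $k^2$ squares of side $n/k$ and we write $\mathbf M$ for the vector of their magnetizations.

\begin{theorem}\label{thm_blocks}
For every $k\geq1$, there is a probability density $f_k$, positive on $\R^{k^2}$ and extending to an entire function, such that, as $n\to\infty$ along the multiples of $k$,
$$\sup_{\mathbf b}\ \abs{\Big(\frac{n^{15/8}}2\Big)^{k^2}\PP_n(\mathbf M=\mathbf b)-f_k\Big(\frac{\mathbf b}{n^{15/8}}\Big)}\ \longrightarrow\ 0\,,$$
where $\mathbf b$ ranges over the integer vectors whose coordinates have the parity of $(n/k)^2$.\end{theorem}

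Hence the block-spin Hamiltonian $-\ln\PP_n(\mathbf M=\cdot)$, rescaled and shifted by a constant, converges locally uniformly to the real-analytic function $-\ln f_k$. Renormalized interactions are known to converge under strong mixing conditions~\cite{BCO}, which fail at the critical point. Our statement is for fixed $k$, and we make no claim about the locality of the limit as $k\to\infty$.

Theorems~\ref{thm_main} and~\ref{thm_blocks} use the convergence of spin correlations on the torus~\cite{BI}, only to know that the limit in law exists. Without this input, they hold for every subsequential limit, with the same constants in~\eqref{eq_tail}. The other theorems do not depend on it.

\subsection{Heuristics for the cutting and the colouring}

We take the idea of colouring clusters to reach an exact value from the method by which Forien~\cite{Forien} bounds the partition function of a model of self-organized criticality. He needs the magnetization of a near-critical Ising model to take one exact value. He first tunes the parameter so that this value is nearly typical. He then cuts a piece off the boundary cluster of the random-cluster configuration and forces its colour. Finally he colours the other clusters size by size, keeping the isolated vertices for the last adjustment. The result is a stretched exponential lower bound. Our Fourier argument has three loosely analogous steps, in which nothing is lost.

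\paragraph{Tuning:} We tune the field rather than the temperature. A field $h$ defines the length $\xi=h^{-8/15}$, below which the system still looks critical.

\paragraph{Cutting:} We do not pay to close edges. In any box of side $\ell\leq\xi$, with probability bounded below, the centre is already cut off from the boundary. Recolouring the detached piece moves the magnetization by an amount of order $\ell^{15/8}$.

\paragraph{Colouring:} We do not prescribe the colours. The $(n/\ell)^2$ boxes are coloured independently, which smooths the law of $M$ at the scale $\ell^{15/8}$, and single vertices do the same at the scale $1$. In Fourier terms, the frequency $t=\ell^{-15/8}$ is damped by $\exp(-cn^2t^{16/15})$. For the scaling limit in zero field, this decay was obtained from clusters of a given size in~\cite{CGN2}. We need it on the lattice, at all frequencies, in a field and for arbitrary boundary conditions.

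\subsection{Influence of the boundary condition}

Bruce's formula does not survive the presence of a boundary. Let $\PP_n^+$ be the critical Ising measure on $R_n=\{1,\dots,n\}^2$, in zero field and with $+$ boundary condition. This is one of the settings of~\cite{CGN2}.

\begin{theorem}\label{thm_plus}
The convergence~\eqref{eq_llt} holds under $\PP_n^+$, with a positive and entire density $f^+$. There exist $p^+>0$, $a'>0$ and $\gamma<7$ such that
$$f^+(x)\ \sim\ p^+x^\gamma\exp\big(-ax^{16}+a'x^8\big)\qquad\text{as }x\to+\infty\,.$$
\end{theorem}

The term $a'x^8$ comes from the sides of the square, and the change of exponent comes from its corners. The corner free energy predicted by Cardy and Peschel~\cite{CP} suggests that $\gamma=6$, but we do not prove this value.

\section{Definitions and notations}\label{sec_defs}

\subsection{Boxes and Ising measures}

Distances are taken in the supremum norm, and $\Lambda_r=[-r,r]^2\cap\Z^2$. Two sets of vertices are \emph{separated} if they are disjoint and no edge joins them. The letters $c,C$ denote positive constants which may change from line to line. We write $M_V=\sum_{x\in V}\sigma_x$, and simply $M$ when $V$ is the whole system.

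For a finite set $V\subset\Z^2$, the Ising measure on $V$ at $\beta_c$, with field $h$ and with the spins outside $V$ frozen to $\tau$, is denoted by $\mu^\tau_{V,h}$. The measure with free boundary condition and zero field is $\mu_V^{\mathrm f}$. For an infinite set $V$ and $h\geq0$, we define $\mu^+_{V,h}$ as the decreasing limit over finite subsets. We put
$$\mu_h=\mu^+_{\Z^2,h}\,,\qquad m_{V,h}(x)=\mu^+_{V,h}(\sigma_x)\,,\qquad m(h)=\mu_h(\sigma_0)\,,\qquad \xi=\xi(h)=\min(h,1)^{-8/15}\,.$$
We have $m(0)=0$ and $m(h)=\psi'(h)$ for $h>0$.

\subsection{The Edwards-Sokal coupling}

Let $\phi^1_V$ be the random-cluster measure with $q=2$ and edge parameter $1-e^{-2\beta_c}$, on the edges which meet $V$, with all the vertices outside $V$ wired together. Let $\mathcal D_\tau$ be the decreasing event that no open path joins two outside vertices where $\tau$ takes opposite values. To sample $\mu^\tau_{V,0}$, one draws $\omega$ from $\phi_V^1(\,\cdot\mid\mathcal D_\tau)$, gives the clusters which reach the outside the sign of $\tau$ there, and colours the other clusters with independent fair signs~\cite{Grimmett}.

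\subsection{Correlation inequalities}

We use the FKG and Griffiths inequalities and the Lee-Yang theorem without further comment, see~\cite{FV}. In particular, $\ln Z_n$ and $\psi$ are holomorphic on $\{\re z>0\}$, where $n^{-2}\ln Z_n$ converges to $\psi$.

The GHS inequality~\cite{GHS} states that, when all fields are non-negative, the second derivatives of $\langle\sigma_x\rangle$ with respect to the fields are non-positive. Thus covariances of spins decrease with the fields, $\psi''$ is non-increasing on $(0,\infty)$, and the effects of two non-negative fields are subadditive. A $+$ boundary condition is an infinite field, so that, for $h\geq0$ and $x\in V\cap V'$,
\begin{equation}\label{eq_ghs}
0\ \leq\ m_{V\cap V',h}(x)-m_{V,h}(x)\ \leq\ m_{V',h}(x)-m(h)\ \leq\ m_{V',0}(x)\,.
\end{equation}
We also need the following inequality of Ding, Song and Sun~\cite[theorem 1.1]{DSS}.

\begin{proposition}\label{prop_dss}
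Consider a ferromagnetic Ising model on a finite graph, in which a set of vertices is frozen entirely to $+$ or entirely to $-$. For every other vertex $o$ and every real-valued, site-dependent field $\mathsf h$, we have $\langle\sigma_o\rangle^+_{\mathsf h}-\langle\sigma_o\rangle^-_{\mathsf h}\leq2\langle\sigma_o\rangle^+_0$.
\end{proposition}

\subsection{Known results at the critical point}

\begin{proposition}\label{prop_known}
The following statements hold.
\begin{enumerate}
\item[(i)] \emph{\cite{DHN}} For every $r\geq1$, under $\phi^1_{\Lambda_{2r}\setminus\Lambda_r}$, the probability that no open path joins $\Lambda_r$ to $\Z^2\setminus\Lambda_{2r}$ is at least $c$.
\item[(ii)] \emph{\cite{DHN}} For every $r\geq1$, we have $m_{\Lambda_r,0}(0)\leq Cr^{-1/8}$, and $\mu^{\mathrm f}_{\Lambda_{2r}}(\sigma_x\sigma_y)\geq cr^{-1/4}$ for $x,y\in\Lambda_r$.
\item[(iii)] \emph{\cite{CJNa}} For $0<h\leq1$, we have $\Cov_{\mu_h}(\sigma_x,\sigma_y)\leq Ce^{-c|x-y|/\xi}$.
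\item[(iv)] \emph{\cite{CJNb}} As $h\downarrow0$, we have $m(h)\sim Bh^{1/15}$.
\item[(v)] \emph{\cite{FF}} The sequence $\cZ_n=Z_n(0)e^{-n^2\psi(0)}$ tends to $(\theta_2+\theta_3+\theta_4)/(2\eta)$, where the Jacobi and Dedekind functions are evaluated at the modulus $i$. This number equals $\cZ$.
\item[(vi)] \emph{\cite{BI}} If $x_1/n,\dots,x_j/n$ converge to distinct points of $(\R/\Z)^2$, then $n^{j/8}\EE_n(\sigma_{x_1}\cdots\sigma_{x_j})$ converges.
\item[(vii)] \emph{\cite{CGN1}} Under $\PP_n^+$, the variable $M/n^{15/8}$ converges in law.
\item[(viii)] \emph{\cite{CHI}} There is $C_\star>0$ such that, for every open rectangle $\Omega$, if $x/r\to u\in\Omega$ as $r\to\infty$, then $r^{1/8}m_{r\Omega\cap\Z^2,0}(x)\to C_\star\operatorname{rad}(u,\Omega)^{-1/8}$, where $\operatorname{rad}$ is the conformal radius.
\end{enumerate}
\end{proposition}

By GHS, (iii) extends to all $h>0$. Since $\psi''$ is monotone, (iv) can be differentiated:
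\begin{equation}\label{eq_chi}
\psi''(h)\ \sim\ \frac B{15}\,h^{-14/15}\qquad\text{as }h\downarrow0\,.
\end{equation}
The function $\psi'$ is concave, takes values in $(0,1)$ and tends to $1$, so $\psi''$ never vanishes. Since $I'$ is the inverse function of $\psi'$, we obtain the equivalents of $I$ and $I''$ given in the introduction.

\subsection{Exponential moments}

The next bound is proved as in~\cite{CGN1}.

\begin{lemma}\label{lem_moments}
For every square $R$ of side $r$, every $\tau$, every $V\subset R$ and every $u\geq0$, we have
$$\mu^\tau_{R,0}\Big(e^{u|M_V|/r^{15/8}}\Big)\ \leq\ 2e^{C(u+u^2)}\,.$$
The same bound holds under $\PP_n$, with $r=n$, for every $V\subset\T_n$.
\end{lemma}

\begin{proof}
Let $d_x$ be the distance from $x$ to $\Z^2\setminus R$. Freezing to $+$ the outside of two separated boxes centred at $x$ and $y$, and using (ii), we get
\begin{equation}\label{eq_twopoint}
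0\ \leq\ \mu^+_{R,0}(\sigma_x\sigma_y)\ \leq\ C\Big((1+|x-y|)^{-1/4}+d_x^{-1/4}+d_y^{-1/4}\Big)\,,\qquad
\EE_n(\sigma_x\sigma_y)\ \leq\ C(1+|x-y|)^{-1/4}\,.
\end{equation}
Summing, we find $\mu^+_{R,0}(M_V^2)\leq Cr^{15/4}$. For $s\geq0$, monotonicity in $\tau$ and GHS give
$$\ln\mu^\tau_{R,0}\big(e^{sM_V}\big)\ \leq\ \ln\mu^+_{R,0}\big(e^{sM_V}\big)\ \leq\ s\,\mu^+_{R,0}(M_V)+\frac{s^2}2\Var_{\mu^+_{R,0}}(M_V)\,.$$
Reversing all spins gives the same bound for $-M_V$. On the torus, we split $V$ into nine parts, each contained in a square of side $\lceil n/3\rceil$, and we use H\"older's inequality and the Markov property.
\end{proof}

\section{Decay of the characteristic function}\label{sec_cut}

This section establishes the following estimate.

\begin{lemma}\label{lem_decay}
Let $\delta\in(0,1]$. There exist $c,C>0$, depending only on $\delta$, such that, for all $r\geq1$, all $\tau$ and all $h,t$ with $0\leq\delta h\leq|t|\leq\pi/2$,
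$$\abs{\mu^\tau_{\Lambda_r,h}\big(e^{itM}\big)}\ \leq\ C\exp\big(-cr^2|t|^{16/15}\big)\,.$$
\end{lemma}

Conditioning on the spins outside a box of radius $\lfloor n/4\rfloor$ shows that the same bound holds, with $r$ replaced by $n$, on the torus and in $R_n$ with field $h$.

\subsection{Cutting a piece out of a box}

\begin{lemma}\label{lem_variance}
For every $\ell\geq1$ and every $\tau$, the variance of $M$ under $\mu^\tau_{\Lambda_{4\ell},0}$ is at least $c\ell^{15/4}$.
\end{lemma}

\begin{proof}
In the Edwards-Sokal coupling, let $U$ be the set of the vertices of $\Lambda_{4\ell}$ which are not connected to the outside. The event $\{\Lambda_{2\ell}\subset U\}$ is decreasing. By FKG, the comparison of boundary conditions and (i),
$$\phi^1_{\Lambda_{4\ell}}\big(\Lambda_{2\ell}\subset U\ \big|\ \mathcal D_\tau\big)\ \geq\ \phi^1_{\Lambda_{4\ell}}\big(\Lambda_{2\ell}\subset U\big)\ \geq\ c\,.$$
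Condition on $U$ and on the states of the edges which are not contained in $U$. This determines $\mathcal D_\tau$ and the spins outside $U$. All the edges leaving $U$ are closed, so the colouring produces on $U$ a configuration of law $\mu_U^{\mathrm f}$. When $\Lambda_{2\ell}\subset U$, Griffiths' inequalities and (ii) show that the conditional variance of $M$ is
$$\sum_{x,y\in U}\mu^{\mathrm f}_U(\sigma_x\sigma_y)\ \geq\ \sum_{x,y\in\Lambda_\ell}\mu^{\mathrm f}_{\Lambda_{2\ell}}(\sigma_x\sigma_y)\ \geq\ c\ell^{15/4}\,.$$
The variance is at least the mean of the conditional variance, which proves the lemma.
\end{proof}

\subsection{Colouring in a weak field}

\begin{lemma}\label{lem_onebox}
There exist $\kappa\in(0,1]$ and $c>0$ such that, for all $\ell\geq1$, all $\tau$, all $0\leq h\leq\ell^{-15/8}$ and all $|s|\leq\kappa$,
$$\abs{\mu^\tau_{\Lambda_{4\ell},h}\Big(e^{isM/\ell^{15/8}}\Big)}\ \leq\ 1-cs^2\,.$$
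\end{lemma}

\begin{proof}
Write $Y=M/\ell^{15/8}$, $\lambda=h\ell^{15/8}\in[0,1]$ and $\nu_h=\mu^\tau_{\Lambda_{4\ell},h}$. The density of $\nu_h$ with respect to $\nu_0$ is $e^{\lambda Y}/\nu_0(e^{\lambda Y})$. By lemma~\ref{lem_moments} and Jensen's inequality, the denominator lies in $[c,C]$. The same lemma then gives $\nu_h(Y^4)\leq C$.

Let $y=\nu_h(Y)$, so that $|y|\leq C$. Lemma~\ref{lem_variance} and the Cauchy-Schwarz inequality yield
$$c\ \leq\ \nu_0\big((Y-y)^2\big)\ \leq\ \nu_0\big((Y-y)^2e^{\lambda Y}\big)^{1/2}\,\nu_0\big((Y-y)^2e^{-\lambda Y}\big)^{1/2}\ \leq\ C\Var_{\nu_h}(Y)^{1/2}\,.$$
If $Y'$ is an independent copy of $Y$ under $\nu_h$, the inequality $\cos u\leq1-u^2/2+u^4/24$ gives
$$\abs{\nu_h\big(e^{isY}\big)}^2\ =\ \EE\cos\big(s(Y-Y')\big)\ \leq\ 1-cs^2+Cs^4\,,$$
and it remains to take $\kappa$ small.
\end{proof}

\subsection{Moving to the whole box}

\begin{proof}[Proof of lemma~\ref{lem_decay}]
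We may assume that $t\neq0$. Let $\ell=\lfloor(\kappa\delta/|t|)^{8/15}\rfloor$.

\paragraph{The case $\ell\geq1$:} The number $s=|t|\ell^{15/8}$ lies in $[\kappa\delta/4,\kappa\delta]$, and $h\ell^{15/8}\leq s/\delta\leq1$. The box $\Lambda_r$ contains at least $cr^2\ell^{-2}-1\geq cr^2|t|^{16/15}-1$ pairwise separated translates of $\Lambda_{4\ell}$. Given the other spins, these boxes are independent. By lemma~\ref{lem_onebox}, each of them contributes a factor of modulus at most $1-c\kappa^2\delta^2/16$ to the conditional expectation of $e^{itM}$.

\paragraph{The case $\ell=0$:} Now $\kappa\delta<|t|\leq\pi/2$ and $h\leq\pi/(2\delta)$. We condition on the odd sublattice. The even spins become independent, and each equals $+$ with a probability $q$ bounded away from $0$ and $1$ in terms of $\delta$. Each of them contributes a factor of squared modulus $1-4q(1-q)\sin^2t\leq1-c$.
\end{proof}

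\section{The local limit theorem}\label{sec_llt}

In this section we prove theorem~\ref{thm_blocks} and the first assertions of theorems~\ref{thm_main} and~\ref{thm_plus}.

\subsection{From convergence in law to local convergence}

\begin{lemma}\label{lem_local}
Let $\mathbf Y_n$ be random vectors in $\Z^j$ whose coordinates have deterministic parities, and let $s_n\to\infty$. Assume that $\mathbf Y_n/s_n$ converges in law and that
$$\abs{\EE e^{i\mathbf t\cdot\mathbf Y_n}}\ \leq\ C\exp\big(-c(s_n|\mathbf t|)^{16/15}\big)\qquad\text{for }|\mathbf t|\leq\pi/2\,.$$
Then the limit has an entire density $u$, and $(s_n/2)^j\,\PP(\mathbf Y_n=\mathbf b)-u(\mathbf b/s_n)$ tends to $0$, uniformly over the vectors $\mathbf b$ with the right parities.
\end{lemma}

\begin{proof}
Let $\varphi_n$ and $\varphi$ be the characteristic functions of $\mathbf Y_n/s_n$ and of its limit. We have $|\varphi(\mathbf s)|\leq C\exp(-c|\mathbf s|^{16/15})$. Since $16/15>1$, the inverse Fourier transform $u$ of $\varphi$ is entire. Moreover,
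$$\Big(\frac{s_n}2\Big)^j\PP(\mathbf Y_n=\mathbf b)\ =\ \frac1{(2\pi)^j}\int_{|\mathbf s|\leq\pi s_n/2}\varphi_n(\mathbf s)\,e^{-i\mathbf s\cdot\mathbf b/s_n}\,d\mathbf s\,,$$
and $\varphi_n\mathbf 1_{|\mathbf s|\leq\pi s_n/2}$ tends to $\varphi$ in $L^1$ by dominated convergence.
\end{proof}

\subsection{Reaching an exact value with two pieces}

An entire density may have real zeros. To exclude them, we let two boxes compensate each other.

\begin{lemma}\label{lem_two}
For every $\lambda>0$, there exist $c>0$ and $r_0$ with the following property. Let $r\geq r_0$, and let $Y,Y'$ be independent and distributed as $M$ under $\mu^\tau_{\Lambda_r,0}$ and $\mu^{\tau'}_{\Lambda_r,0}$, for arbitrary $\tau,\tau'$. Then $\PP(Y+Y'=b)\geq cr^{-15/8}$ for every even $b$ with $|b|\leq\lambda r^{15/8}$.
\end{lemma}

\begin{proof}
Otherwise, $r^{15/8}\PP(Y+Y'=b)$ tends to $0$ along some sequence of $(r,\tau,\tau',b)$ with $r\to\infty$. By lemma~\ref{lem_moments}, we may assume that $Y/r^{15/8}$ and $Y'/r^{15/8}$ converge in law, and that $b/r^{15/8}\to x$. Lemma~\ref{lem_decay} with $h=0$ allows us to apply lemma~\ref{lem_local} to $Y$, to $Y'$ and to $Y+Y'$. The first two limits have entire densities $u$ and $u'$, and the third gives $\int u(y)u'(x-y)\,dy=0$. This is impossible, because $u$ and $u'$ are non-negative with isolated zeros.
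\end{proof}

\subsection{Moving to the torus}

\begin{proof}[Proof of theorem~\ref{thm_blocks}]
By the Gaussian inequality of Newman~\cite{Newman}, the correlation $\EE_n(\sigma_{x_1}\cdots\sigma_{x_j})$ is at most the sum over pairings of the products of two-point functions. With~\eqref{eq_twopoint}, this shows that the rescaled correlations of (vi), seen as step functions on $(\R/\Z)^{2j}$, are bounded in $L^2$. Hence all the mixed moments of $\mathbf M/n^{15/8}$ converge. By lemma~\ref{lem_moments}, this vector converges in law.

Given $\mathbf t$, we choose a block where the coordinate of $\mathbf t$ has maximal modulus, and we condition outside a box of radius $r=\lfloor n/(10k)\rfloor$ contained in it. Lemma~\ref{lem_decay} then provides the hypothesis of lemma~\ref{lem_local} with $s_n=n^{15/8}$. This proves everything except positivity.

Fix $\mathbf x\in\R^{k^2}$, and take $\mathbf b$ with the right parities and $\mathbf b/n^{15/8}\to\mathbf x$. Place two translates of $\Lambda_r$ in each block, all of them pairwise separated, and condition on the remaining spins. By lemma~\ref{lem_moments}, with probability at least $1/2$, these remaining spins contribute at most $Cn^{15/8}$ in absolute value to each block. On this event, lemma~\ref{lem_two} shows that each pair of boxes brings its block to the required value with probability at least $cn^{-15/8}$, independently of the other pairs. Therefore $f_k(\mathbf x)>0$.
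\end{proof}

The case $k=1$ gives~\eqref{eq_llt}, and $f=f_1$ is even by symmetry. Under $\PP_n^+$, the same proof applies, with the convergence in law given by (vii).

\section{Finite-size corrections on the torus}\label{sec_fs}

We now study $E_n(z)=\ln Z_n(z)-n^2\psi(z)$, with the aim of proving the following bound.

\begin{lemma}\label{lem_fs}
Let $h_0\geq1$. There exist $c,C>0$ such that, for all $n\geq3$ and $0<h\leq h_0$,
$$|z-h|\leq h/4\qquad\Rightarrow\qquad|E_n(z)|\ \leq\ C\exp\big(-cnh^{8/15}\big)\,.$$
\end{lemma}

The decay (iii) concerns two spins in the full plane. Summing it over the boundary of a box would cost a power of $\xi$, which we cannot afford. The first three paragraphs below avoid this loss.

\subsection{The cost of a boundary condition at a macroscopic distance}

In zero field, a mixing estimate for arbitrary boundary spins was proved in~\cite{LS}. We need a bound on ratios which is uniform in the field. We obtain it from a cross-ratio of partition functions, a quantity also used for the random-field model in~\cite{AHP}.

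\begin{lemma}\label{lem_ratio}
There exists $K$ such that, for all $s\geq1$, all $h\in\R$, all $\tau,\tau'$ and every function $F\geq0$ of the spins in $\Lambda_s$, we have $\mu^\tau_{\Lambda_{2s},h}(F)\leq K\mu^{\tau'}_{\Lambda_{2s},h}(F)$.
\end{lemma}

\begin{proof}
Let $W(\eta,\tau)$ be the partition function of the annulus $\Lambda_{2s}\setminus\Lambda_s$, with spins $\eta$ in $\Lambda_s$ and $\tau$ outside $\Lambda_{2s}$. We define
$$\rho(\eta,\tau)\ =\ \ln\frac{W(\eta,\tau)\,W(-,-)}{W(\eta,-)\,W(-,\tau)}\,,\qquad J=\frac{\rho(+,+)}4\,.$$
The ratio $W(\eta,\tau)/W(\eta,-)$ is the expectation of an increasing function under the boundary condition $(\eta,-)$, so it increases with $\eta$. Hence $\rho$ is increasing in $\eta$, and likewise in $\tau$. Since $\rho(-,\tau)=0$, we have $0\leq\rho\leq4J$. The law of the spins in $\Lambda_s$ under $\mu^\tau_{\Lambda_{2s},h}$ is proportional to $e^{\rho(\eta,\tau)}$ times a weight which does not depend on $\tau$. We can therefore take $K=e^{8J}$, provided that $J$ is bounded.

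Contract $\Lambda_s$ into a single vertex $o$ carrying a field $\lambda$, and keep the field $h$ in the annulus. With $\pm$ outside $\Lambda_{2s}$, the mean of $\sigma_o$ is $\tanh(\lambda+\lambda_0\pm J)$, for some $\lambda_0$ independent of $\lambda$. We choose $\lambda=-\lambda_0$. By proposition~\ref{prop_dss}, $\tanh J$ is at most the zero-field mean of $\sigma_o$ with $+$ outside. This mean is the probability that $o$ is connected to the outside in the random-cluster model on the contracted graph. That model is dominated by $\phi^1_{\Lambda_{2s}\setminus\Lambda_s}$, so (i) gives $\tanh J\leq1-c$.
\end{proof}

\subsection{Decorrelation of two half-planes}

The next lemma rests on the observation of Lebowitz~\cite{Lebowitz} and Simon~\cite{Simon} that, in a positively associated system, the two-point function controls the gap of the transfer matrix.

\begin{lemma}\label{lem_gap}
Let $h>0$ and $j\geq0$. If $F$ and $G$ are local functions of the spins in $\{x_1\leq-j\}$ and in $\{x_1\geq j\}$ respectively, then, under $\mu_h$,
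$$\abs{\Cov(F,G)}\ \leq\ e^{-cj/\xi}\sqrt{\Var(F)\Var(G)}\,.$$
\end{lemma}

\begin{proof}
If $F$ has support $V$, the two functions $\|F\|_\infty M_V\pm F$ are increasing. By FKG, any two local functions with supports $V,V'$ therefore satisfy
\begin{equation}\label{eq_lebowitz}
\abs{\Cov(F,G)}\ \leq\ \|F\|_\infty\|G\|_\infty\Cov(M_V,M_{V'})\,.
\end{equation}
Let $\vartheta$ be the reflection in the line $\{x_1=0\}$, and let $T$ be the unit translation to the right. On the centred local functions of the spins in $\{x_1\geq0\}$, consider $\langle F,G\rangle=\mu_h(\vartheta F\cdot G)$. This symmetric form is positive semidefinite. Indeed, in a symmetric box and given the column $x_1=0$, the two halves are independent and have mirror laws. Moreover, $\langle TF,G\rangle=\langle F,TG\rangle$.

Put $u_j=\langle T^jF,T^jF\rangle=\langle F,T^{2j}F\rangle$. The Cauchy-Schwarz inequality gives $u_j\leq\sqrt{u_0u_{2j}}$, hence
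$$u_j\ \leq\ u_0^{1-2^{-k}}\,u_{2^kj}^{\,2^{-k}}\qquad\text{for all }k\geq1\,.$$
By~\eqref{eq_lebowitz} and (iii), we have $u_j\leq C_Fe^{-cj/\xi}$, where $c$ does not depend on $F$. Letting $k\to\infty$ removes the constant $C_F$, so that $u_j\leq e^{-cj/\xi}u_0\leq e^{-cj/\xi}\Var(F)$. The covariance in the statement has the form $\langle T^jF',T^jG'\rangle$, where $F'$ and $G'$ are centred and have the same variances as $F$ and $G$. One more application of the Cauchy-Schwarz inequality concludes the proof.
\end{proof}

\subsection{Control of the influence of the boundary}

\begin{lemma}\label{lem_influence}
Let $h>0$, let $V\subset\Z^2$, and let $x\in V$ be at distance $r\geq1$ from $\Z^2\setminus V$. Then
$$0\ \leq\ m_{V,h}(x)-m(h)\ \leq\ \Delta(r)\,,\qquad\text{where}\qquad\Delta(r)=Cr^{-1/8}e^{-cr/\xi}\,.$$
\end{lemma}

\begin{proof}
By monotonicity, we may take $x=0$ and $V=\Lambda_{r-1}$. We may also assume that $r\geq20$, and we put $s=\lfloor r/20\rfloor$. We cover the set $\{|y|=r\}$ with a bounded number of boxes $y_i+\Lambda_s$, with $|y_i|=r$. Let $\mathcal E_i$ be the event that all the spins of $y_i+\Lambda_s$ are $+$. By monotonicity and repeated use of~\eqref{eq_ghs},
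$$m_{V,h}(0)-m(h)\ \leq\ \mu_h\Big(\sigma_0\ \Big|\ \bigcap_i\mathcal E_i\Big)-m(h)\ \leq\ \sum_i\Big(\mu_h(\sigma_0\mid\mathcal E_i)-m(h)\Big)\,.$$
The boxes $\Lambda_s$ and $y_i+\Lambda_{2s}$ are separated. By the Markov property, the $i$-th term equals $\Cov(F,G_i)$, where
$$F(\sigma)=\mu^\sigma_{\Lambda_s,h}(\sigma_0)\qquad\text{and}\qquad G_i(\sigma)=\frac{\mu^\sigma_{y_i+\Lambda_{2s},h}(\mathcal E_i)}{\mu_h(\mathcal E_i)}\,.$$
Proposition~\ref{prop_dss} and (ii) bound the oscillation of $F$ by $Cs^{-1/8}$, and lemma~\ref{lem_ratio} gives $0\leq G_i\leq K$. The supports of $F$ and $G_i$ lie on opposite sides of a horizontal or vertical strip of width $r/2$. The result follows from lemma~\ref{lem_gap}.
\end{proof}

\subsection{Moving to the partition function}

\begin{lemma}\label{lem_real}
For all $n\geq3$ and $h>0$, we have $|E_n(h)|\leq Ce^{-cn/\xi}$.
\end{lemma}

\begin{proof}
Assume first that $n\geq12$, and let $r=\lfloor n/4\rfloor-2$, so that $\Lambda_{2r+3}$ embeds in $\T_n$. The function
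$$\Phi(\sigma)\ =\ m_{\Lambda_r,h}(0)-\mu^\sigma_{\Lambda_r,h}(\sigma_0)$$
is non-negative and depends only on the spins in $\Lambda_{r+1}$. On $\Lambda_{2r+2}$, both $\PP_{n,h}$ and $\mu_h$ are mixtures of the measures $\mu^\tau_{\Lambda_{2r+2},h}$. Lemmas~\ref{lem_ratio} and~\ref{lem_influence} give $\EE_{n,h}(\Phi)\leq K\mu_h(\Phi)\leq K\Delta(r+1)$. Therefore,
$$|E_n'(h)|\ =\ n^2\abs{\EE_{n,h}(\sigma_0)-m(h)}\ =\ n^2\abs{\EE_{n,h}(\Phi)-\mu_h(\Phi)}\ \leq\ Cn^{15/8}e^{-cn/\xi}\,.$$
After increasing $C$, this holds for all $n\geq3$. We also have $|E_n'(h)|\leq Cn^2e^{-2h}$, because each spin equals $-$ with probability at most $Ce^{-2h}$.

Finally, $1\leq Z_n(h)e^{-n^2(2\beta_c+h)}\leq(1+e^{-2h})^{n^2}$, which shows that $E_n(h)\to0$ as $h\to\infty$. We can thus integrate the derivative from $h$ to $\infty$. The minimum of our two bounds has an integral over $[1,\infty)$ of at most $Ce^{-cn}$. If $h<1$, the substitution $y=h'n^{15/8}$ bounds the integral over $h'\in[h,1]$ by
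$$C\int_{hn^{15/8}}^\infty e^{-cy^{8/15}}dy\ \leq\ Ce^{-cn/\xi}\,.\qedhere$$
\end{proof}

We leave the real axis by means of an elementary lemma.

\begin{lemma}\label{lem_complex}
Let $y>0$ and $N\geq0$, and let $E$ be holomorphic on $\{|z-y|<y\}$. Assume that $\re E\leq C_1(1+N^2)$ on $\{|z-y|\leq3y/4\}$, and that $|E|\leq C_1e^{-c_1N}$ on $[y/2,3y/2]$. Then $|E|\leq Ce^{-cN}$ on $\{|z-y|\leq y/4\}$, where $c,C$ depend only on $c_1,C_1$.
\end{lemma}

\begin{proof}
The Borel-Carath\'eodory inequality gives $|E|\leq C(1+N^2)$ on $\{|z-y|\leq y/2\}$. Consider the upper or the lower half of this disc. Seen from a point with $|z-y|\leq y/4$, the real diameter has harmonic measure at least an absolute constant. The result follows from the subharmonicity of $\ln|E|$.
\end{proof}

\begin{proof}[Proof of lemma~\ref{lem_fs}]
Let $N=nh^{8/15}$. For $|z-h|<h$, we have $|Z_n(z)|\leq Z_n(\re z)\leq Z_n(2h)$, and hence $\re\psi(z)\leq\psi(2h)$. By (iv), we have $\psi(2h)-\psi(h)\leq Ch^{16/15}$, so the Borel-Carath\'eodory inequality yields
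\begin{equation}\label{eq_psi}
|\psi(z)-\psi(h)|\ \leq\ Ch^{16/15}\qquad\text{for }|z-h|\leq3h/4\,.
\end{equation}
On this disc, $\re E_n(z)\leq E_n(2h)+n^2\big(\psi(2h)-\re\psi(z)\big)\leq C(1+N^2)$. It remains to apply lemma~\ref{lem_complex}, whose second hypothesis is given by lemma~\ref{lem_real}.
\end{proof}

\section{Side and corner corrections in a square}\label{sec_plus}

Let $\Psi^+(z)=\int e^{zx}f^+(x)\,dx$. By lemma~\ref{lem_moments}, this is the locally uniform limit of $\EE_n^+\exp(zM/n^{15/8})$. This section proves the following expansion.

\begin{lemma}\label{lem_plus}
There exist $B_1>0$, $B_2<0$ and $C_0\in\R$ such that, for $y\geq4$ and $|z-y|\leq y/4$,
$$\ln\Psi^+(z)=L(z)+O\big(e^{-cy^{8/15}}\big)\,,\qquad\text{where}\qquad L(z)=Az^{16/15}+\frac{15}2B_1z^{8/15}+4B_2\ln z+C_0\,.$$
\end{lemma}

\subsection{Decomposition of the mean magnetization}

Let $0<h\leq1$. We consider the half-plane $H=\{x_1\geq1\}$ and the quadrant $Q=\{x_1\geq1,\ x_2\geq1\}$. For $i,j\geq1$, we define
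$$u(i)=m_{H,h}(i,0)-m(h)\qquad\text{and}\qquad w(i,j)=m_{Q,h}(i,j)-m(h)-u(i)-u(j)\,.$$
By~\eqref{eq_ghs} and lemma~\ref{lem_influence},
\begin{equation}\label{eq_uw}
0\leq u(i)\leq\Delta(i)\qquad\text{and}\qquad-\Delta\big(\max(i,j)\big)\leq w(i,j)\leq0\,.
\end{equation}
We put $S(h)=\sum_iu(i)$ and $W(h)=\sum_{i,j}w(i,j)$.

\begin{lemma}\label{lem_decomposition}
For every even $n\geq\xi$, we have
$$\mu^+_{R_n,h}(M)\ =\ n^2m(h)+4nS(h)+4W(h)+O\big(n^{15/8}e^{-cn/\xi}\big)\,.$$
Moreover, for $h$ small enough, both $h^{7/15}S(h)$ and $-hW(h)$ lie in $[c,C]$.
\end{lemma}

\begin{proof}
By symmetry, the mean of $M$ is four times the sum of $m_{R_n,h}$ over $\{1,\dots,n/2\}^2$. The square $R_n$ is the intersection of $Q$ with a quadrant whose complement is at distance more than $n/2$ from these points. By~\eqref{eq_ghs} and lemma~\ref{lem_influence}, replacing $m_{R_n,h}$ with $m_{Q,h}$ costs at most $\Delta(n/2)$ per point. We then write $m_{Q,h}=m(h)+u(i)+u(j)+w(i,j)$, and we extend the sums of $u$ and $w$ to infinity using~\eqref{eq_uw}. This gives the expansion. The bounds $S\leq C\xi^{7/8}=Ch^{-7/15}$ and $-W\leq C\xi^{15/8}=C/h$ also follow from~\eqref{eq_uw}.

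For the lower bounds, note that (viii) extends to $H$ and $Q$. Indeed, by~\eqref{eq_ghs} and (ii), intersecting these domains with $\Lambda_{\lambda r}$ changes the magnetization by $O((\lambda r)^{-1/8})$, and we can let $\lambda\to\infty$. The conformal radius at $(i,j)$ is $2i$ for $H$ and $2ij/\sqrt{i^2+j^2}$ for $Q$. Hence, for $r$ large and $i,j\in[r,2r]$,
$$m_{H,0}(i,0)\ \geq\ 0.8\,C_\star r^{-1/8}\qquad\text{and}\qquad m_{Q,0}(i,j)\ \leq\ C_\star r^{-1/8}\,.$$
Take $r=\epsilon\xi$, with $\epsilon$ a constant so small that (iv) gives $m(h)\leq0.1\,C_\star r^{-1/8}$. Then $u(i)\geq0.7\,C_\star r^{-1/8}$. The last inequality of~\eqref{eq_ghs} gives $m_{Q,h}-m(h)\leq m_{Q,0}$, so that $w(i,j)\leq-0.4\,C_\star r^{-1/8}$. Summing over $i,j\in[r,2r]$, and using the signs in~\eqref{eq_uw} for the other terms, we obtain $S\geq c\xi^{7/8}$ and $-W\geq c\xi^{15/8}$.
\end{proof}

\subsection{Moving to the scaling limit}

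\begin{proof}[Proof of lemma~\ref{lem_plus}]
By lemma~\ref{lem_decomposition}, there is a sequence $h\to0$ along which $h^{7/15}S(h)\to B_1>0$ and $hW(h)\to B_2<0$. Given $y\geq2$, we choose even integers $n$ such that $hn^{15/8}\to y$ along this sequence. Dividing the expansion of lemma~\ref{lem_decomposition} by $n^{15/8}$ and using (iv), we get
$$(\ln\Psi^+)'(y)\ =\ By^{1/15}+4B_1y^{-7/15}+4B_2y^{-1}+O\big(e^{-cy^{8/15}}\big)\,.$$
Integration gives the lemma for real $z$. By the theorems of Lee-Yang and Hurwitz, $\Psi^+$ has no zero in $\{\re z>0\}$. On $\{|z-y|\leq3y/4\}$, both $|L(z)|$ and $\ln|\Psi^+(z)|\leq\ln\Psi^+(\re z)$ are at most $Cy^{16/15}$. Lemma~\ref{lem_complex}, applied to $\ln\Psi^+-L$ with $N=y^{8/15}$, concludes the proof.
\end{proof}

\section{Conclusion}\label{sec_conclusion}

It remains to insert the preceding estimates into the inversion formula.

\begin{proof}[Proof of theorem~\ref{thm_lattice}]
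All the constants may depend on $\varepsilon$. Let $s=b/n^2$ and let $h$ solve $\psi'(h)=s$, so that $I(s)=hs-\psi(h)+\psi(0)$ and $I''(s)=1/\psi''(h)$. The field $h$ is bounded, and it is of the order of $s^{15}$ by (iv). Hence $N=nh^{8/15}$ is of the order of $b^8/n^{15}\geq1$. We put $v=n^2\psi''(h)$. By~\eqref{eq_chi}, $vh^2$ is of the order of $N^2$.

Let $\delta\leq1/4$ be a small constant, with $\delta h\leq\pi/2$. By lemmas~\ref{lem_decay} and~\ref{lem_real}, the range $|t|\geq\delta h$ contributes to the integral in~\eqref{eq_inversion} at most
$$Ce^{n^2\psi(h)-hb}\int_{\delta h}^\infty e^{-cn^2t^{16/15}}dt\ \leq\ Ce^{n^2\psi(h)-hb}\,h\,e^{-cN^2}\,.$$
For $|t|\leq\delta h$, lemma~\ref{lem_fs} gives $Z_n(h+it)=e^{n^2\psi(h+it)}\big(1+O(e^{-cN})\big)$. We set $t=u/\sqrt v$. By~\eqref{eq_psi} and Cauchy's estimates,
$$n^2\big(\psi(h+it)-\psi(h)-its\big)\ =\ -\frac{u^2}2-i\lambda u^3+O\Big(\frac{u^4}{N^2}\Big)\,,$$
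where $\lambda=O(1/N)$ is real. If $\delta$ is small enough, the last two terms have total modulus at most $u^2/4$. The exponential of the right-hand side is then
$$e^{-u^2/2}\big(1-i\lambda u^3\big)+O\Big(N^{-2}(u^4+u^6)e^{-u^2/4}\Big)\,.$$
The range of $u$ is symmetric and has length at least $cN$, so the cubic term integrates to zero. Altogether, the integral in~\eqref{eq_inversion} equals $e^{n^2\psi(h)-hb}\sqrt{2\pi/v}\,\big(1+O(N^{-2})\big)$. Dividing by $\pi Z_n(0)=\pi\cZ_ne^{n^2\psi(0)}$ gives the formula, and $\cZ_n\to\cZ$ by (v).
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm_main}]
Only~\eqref{eq_tail} is left. Let $\Psi(z)=\int e^{zx}f(x)\,dx$. By lemma~\ref{lem_moments}, it is the limit of $Z_n(zn^{-15/8})/Z_n(0)$.

\paragraph{The Laplace transform:} By (iv), $n^2\big(\psi(zn^{-15/8})-\psi(0)\big)$ tends to $Az^{16/15}$ for real $z>0$. By~\eqref{eq_psi} and Vitali's theorem, this extends to $|z-y|\leq y/4$, for every $y>0$. Letting $n\to\infty$ in lemmas~\ref{lem_fs} and~\ref{lem_decay}, and using (v), we obtain, for $y\geq1$,
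\begin{align}
\cZ\,\Psi(y+it)\ &=\ e^{A(y+it)^{16/15}}\Big(1+O\big(e^{-cy^{8/15}}\big)\Big)&&\text{if }|t|\leq y/4\,,\label{eq_small}\\
|\Psi(y+it)|\ &\leq\ C\,\Psi(y)\,e^{-c|t|^{16/15}}&&\text{if }|t|\geq y/4\,.\label{eq_large}
\end{align}
For $t\geq0$, the derivative in $t$ of $\re(y+it)^{16/15}$ is $-\frac{16}{15}\im(y+it)^{1/15}\leq-ct(y+t)^{-14/15}$. Hence, for all real $t$,
\begin{equation}\label{eq_real}
\re(y+it)^{16/15}\ \leq\ y^{16/15}-ct^2(y+|t|)^{-14/15}\,.
\end{equation}

\paragraph{Comparison with the stable law:} For $x$ large, we take $y=(x/B)^{15}$, so that $Ay^{16/15}-xy=-ax^{16}$. Fourier inversion gives
$$f(x)=\frac1{2\pi}\int_\R\Psi(y+it)\,e^{-(y+it)x}\,dt\qquad\text{and}\qquad g(x)=\frac1{2\pi}\int_\R e^{A(y+it)^{16/15}-(y+it)x}\,dt\,.$$
By~\eqref{eq_small},~\eqref{eq_large} and~\eqref{eq_real},
\begin{equation}\label{eq_difference}
|\cZ f(x)-g(x)|\ \leq\ Cy\,e^{-ax^{16}}e^{-cy^{8/15}}\ \leq\ Ce^{-ax^{16}-c'x^8}\,.
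\end{equation}

\paragraph{The stable tail:} We put $v=\frac B{15}y^{-14/15}=(240\,ax^{14})^{-1}$ and $t=u/\sqrt v$. As $x\to\infty$ with $u$ fixed,
\begin{equation}\label{eq_gauss}
A(y+it)^{16/15}-Ay^{16/15}-itx\ \longrightarrow\ -\frac{u^2}2\,.
\end{equation}
By~\eqref{eq_real}, the real part of the left-hand side is at most $-c\min(u^2,|u|^{16/15})$. Dominated convergence yields
$$g(x)\ \sim\ \frac{e^{-ax^{16}}}{\sqrt{2\pi v}}\ =\ \sqrt{\frac{120\,a}\pi}\ x^7e^{-ax^{16}}\,.$$
Together with~\eqref{eq_difference}, this proves~\eqref{eq_tail}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm_plus}]
The local limit theorem was proved in section~\ref{sec_llt}. For the tail, we keep $y$, $v$ and $t=u/\sqrt v$ as above. The bound~\eqref{eq_large} holds for $\Psi^+$, by lemma~\ref{lem_decay}, so the range $|t|\geq y/4$ is negligible in the inversion integral. For $|t|\leq y/4$, we use lemma~\ref{lem_plus}. The quantity $L(y+it)-L(y)-itx$ is the left-hand side of~\eqref{eq_gauss} plus
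$$\frac{15}2B_1\Big((y+it)^{8/15}-y^{8/15}\Big)+4B_2\ln\Big(1+\frac{it}y\Big)\,.$$
This additional term has real part $O(u^2y^{-8/15})$. For fixed $u$, it tends to $i\lambda u$, where $\lambda=4B_1\sqrt{15/B}$. By dominated convergence,
$$f^+(x)\ \sim\ \frac{e^{-\lambda^2/2}}{\sqrt{2\pi v}}\ e^{L(y)-xy}\ =\ p^+x^{7+60B_2}\exp\Big(-ax^{16}+\frac{15B_1}{2B^8}\,x^8\Big)\,,$$
for some $p^+>0$. Since $B_1>0$ and $B_2<0$, the theorem follows.
\end{proof}

\end{document}
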